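\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{Slice disks with non-ribbon metabolizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{MainIntro}{Theorem \ref{Thm_Main}}
\newtheorem*{DistIntro}{Theorem \ref{Thm_Distance}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Al{\mathcal{A}}
\newcommand\m{\mathfrak{m}}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\maketitle

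\begin{abstract}
We show that every metabolizer of the sum of a torus knot and its inverse is the kernel, on Alexander modules, of a smooth fibered slice disk in the 4-ball. For the $(2,9)$ torus knot, infinitely many of these metabolizers come from no ribbon disk, and Casson--Gordon invariants fail to vanish on characters which annihilate them.

Thus the slice-ribbon problem has a negative answer once the metabolizer is prescribed, and Gilmer's vanishing statement for the metabolizer of a slice disk is false. The knots themselves are ribbon, so Fox's problem is not settled.
\end{abstract}
\tableofcontents

\section{Introduction}
A knot $K\subseteq S^3$ is slice if it bounds a smooth disk $D\subseteq B^4$, and ribbon if $D$ can be chosen without local maxima. Fox asked whether the two notions agree \cite{Fox}.

The first piece of information that a disk leaves on its boundary is its kernel on Alexander modules,
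$$P(D)=\ker\big(\Al(K)\to\Al(D)\otimes\Q\big).$$
This is a metabolizer of the Blanchfield form \cite{Hillman,Friedl}. Many obstructions to sliceness proceed by listing the metabolizers of a knot and excluding them one at a time. It is therefore natural to ask Fox's question for one metabolizer at a time.
\begin{quote}
\textbf{Question 1.} Is the kernel of a slice disk always the kernel of a ribbon disk?
\end{quote}
Slice disks which are not ribbon are easily made by connected sum with a knotted sphere, but this does not change the kernel.

The question is tied to a problem in Casson--Gordon theory. Casson and Gordon \cite{CG86} attach an invariant $\tau(K,\chi)$ to a character $\chi$ on the first homology of a cyclic branched cover of $K$. When the degree of the cover and the order of $\chi$ are prime powers, it vanishes if $\chi$ extends over the branched cover of a slice disk. Gilmer \cite{Gilmer83,Gilmer93} combined this with Levine's algebraic obstruction, by arguing that the characters determined by the metabolizer of the disk do extend. Letsche \cite{Letsche} proposed a related obstruction using eta invariants.

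Friedl \cite{Friedl} found a gap in these arguments. They need the kernel of the disk in a finite branched cover to be the image of $P(D)$, which holds for ribbon disks but had not been proved in general. Gilmer and Livingston \cite{GL} recovered the vanishing statement away from a finite set of primes depending on the disk. As far as we know, it has remained open whether any prime has to be excluded.
\begin{quote}
\textbf{Question 2.} If $D$ is a slice disk for $K$, does $\tau(K,\chi)$ vanish for every character $\chi$ of prime power order on the double branched cover which annihilates $P(D)$?
\end{quote}

\subsection{Results}
We answer both questions in the negative. Write $-T$ for the reversed mirror image of a knot $T$. We call a locally flat disk in a homology 4-ball \emph{homology ribbon} if $\Al(K)\to\Al(D)$ is onto. Ribbon disks and homotopy ribbon disks have this property.

\begin{MainIntro}
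Let $T$ be a non-trivial torus knot and $K=T\#-T$. Every metabolizer of $K$ is the kernel of a smooth fibered slice disk in $B^4$.

If $T=T_{2,r^2}$ for an odd prime $r$, infinitely many of these metabolizers $P$ have the following properties:
\begin{itemize}
\item[(a)] $P$ is not the kernel of a homology ribbon disk in any homology 4-ball, and
\item[(b)] there is a character $\chi$ of order $r$ on the double branched cover of $K$ which annihilates $P$ and has $\tau(K,\chi)\neq0$.
\end{itemize}
\end{MainIntro}

In particular every odd prime occurs as an exceptional prime for some disk.

The failure in (a) cannot be repaired by a bounded number of modifications of the disk. We measure this with the stabilization distance $d$ of Definition \ref{Def_Distance}, which counts tubes and ignores knotted spheres, in the manner of Miller and Powell \cite{MP}.

\begin{DistIntro}
For each $m\geq1$, the sum of $m$ copies of $T_{2,9}\#-T_{2,9}$ bounds a smooth disk $D_m\subseteq B^4$ such that $d(D_m,D')\geq m/2$ for every homology ribbon disk $D'\subseteq B^4$ with the same boundary.
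\end{DistIntro}

We stress what is not proved. The knots $T\#-T$ are ribbon, through other metabolizers, so we give no counterexample to Fox's conjecture. For the same reason we do not contradict the existential form of Gilmer's statement, which asks only for \emph{some} metabolizer with vanishing invariants. What we show is that the metabolizer of a given slice disk need not be one.

The disks are built from annuli in $S^3\times I$ which are invariant under a circle action. Circle actions are a classical source of fibered surfaces in dimension four \cite{Zeeman,Pao}. We vary the annulus by surgery on an unknotted curve in the orbit space, and we control that curve by crossing changes, following Levine's realization of Alexander polynomials \cite{Levine}. The resulting invariant is a specialization of the Gassner representation of string links \cite{KLW}. Fibered \emph{homotopy ribbon} disks for the same knots were studied by Meier and Zupan \cite{MZ}. The obstruction we use is the signature argument of \cite{CG78}.

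\subsection{Outline}
Section \ref{Sec_Background} recalls kernels, metabolizers and signature defects.

Section \ref{Sec_Construction} associates a slice disk to a suitable curve in the orbit space and states the main theorem.

Section \ref{Sec_Realization} computes the kernels of these disks and shows that all metabolizers occur.

Section \ref{Sec_Obstruction} exhibits the metabolizers which are not ribbon.

Section \ref{Sec_Distance} proves the bound on stabilization distance.

\section{Metabolizers and signature defects}\label{Sec_Background}
All manifolds are oriented, $I=[0,1]$ and $\Lambda=\Z[t^{\pm1}]$, with the involution $\bar t=t^{-1}$. Homology has integer coefficients unless otherwise indicated, and homology balls are integral.

\begin{definition}
Let $K\subseteq S^3$ be a knot, and $D$ a connected locally flat surface with boundary $K$ in a homology 4-ball with boundary $S^3$. The \textbf{Alexander modules} $\Al(K)$ and $\Al(D)$ are the first homology groups of the infinite cyclic covers of the complements. The \textbf{kernel} of $D$ is
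$$P(D):=\ker\big(\Al(K)\to\Al(D)\otimes\Q\big).$$
A disk $D$ is \textbf{homology ribbon} if $\Al(K)\to\Al(D)$ is onto. It is \textbf{fibered} if its exterior fibers over the circle.
\end{definition}

The exterior of a ribbon disk is obtained from that of its boundary by attaching handles of index at least 2. The inclusion is therefore onto on fundamental groups, and the disk is homology ribbon.

All our knots are fibered, and for these the usual notion of metabolizer takes the following form.
\begin{definition}
Let $K$ be a fibered knot, so that $\Al(K)$ is the first homology of the fiber. A \textbf{metabolizer} of $K$ is a $\Lambda$-submodule $P\subseteq\Al(K)$ which, as an abelian group, is a direct summand of half rank, and on which the intersection form of the fiber vanishes.
\end{definition}

Let $\Sigma(K)$ be the double branched cover of $K$, and $\Sigma(D)$ that of the homology ball along a disk $D$. We use two standard facts \cite{CG86,Hillman}. The manifold $\Sigma(D)$ is a rational homology ball, and there are identifications compatible with inclusion
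\begin{equation}\label{Eq_Branched}
H_1(\Sigma(K))=\Al(K)/(t+1)\Al(K),\qquad H_1(\Sigma(D))=\Al(D)/(t+1)\Al(D).
\end{equation}
A character of $H_1(\Sigma(K))$ \textbf{annihilates} $P\subseteq \Al(K)$ if it vanishes on the image of $P$.

\begin{definition}
Let $M$ be a closed 3-manifold and $\chi:H_1(M)\to\Z/r$. Write $\C_\chi$ for the local system on which $1\in\Z/r$ acts by $e^{2\pi i/r}$. The \textbf{nullity} is $\eta(M,\chi):=\dim H_1(M;\C_\chi)$. If $k\geq1$ copies of $(M,\chi)$ bound a compact 4-manifold $V$ over $\Z/r$, the \textbf{signature defect} is
$$\sigma(M,\chi):=\tfrac1k\big(\sign(V;\C_\chi)-\sign(V)\big).$$
\end{definition}

This invariant is due to Atiyah--Singer and Casson--Gordon, see \cite{CG78}. It is additive under connected sum and changes sign with the orientation. One may take $V$ to be topological, because the oriented topological bordism of $B\Z/r$ is rationally that of a point. We need the following two results.

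\begin{proposition}[{\cite[Lemma 3.1]{CG78}}]\label{Prop_Lens}
Let $L$ be obtained by $q$-surgery on the unknot, let $r$ divide $q$, and let $\chi$ send the meridian to $j\in\Z/r$ with $0<j<r$. Up to a sign which depends only on the orientation of $L$,
$$\sigma(L,\chi)=\frac{2qj(r-j)}{r^2}-1.$$
\end{proposition}

\begin{proposition}[{\cite[Theorem 3]{CG86}}]\label{Prop_Tau}
Let $\chi$ be a character of prime order on $H_1(\Sigma(K))$ whose associated cover is a rational homology sphere. The signature of $\tau(K,\chi)$ at $1$ differs from $\sigma(\Sigma(K),\chi)$ by at most $1$. In particular $\tau(K,\chi)\neq0$ whenever $|\sigma(\Sigma(K),\chi)|>1$.
\end{proposition}

\section{Invariant annuli and main result}\label{Sec_Construction}
\subsection{The circle action}
Fix coprime integers $p,q\geq2$ and put $n=pq$. Let $S^1$ act on $S^3\subseteq\C^2$ by $\theta\cdot(z,w)=(\theta^qz,\theta^pw)$. The torus knot
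$$T=T_{p,q}=\{z^p+w^q=0\}\cap S^3$$
is a free orbit. Let $N$ be an invariant tubular neighborhood of $T$, and $X$ the closure of its complement. The Milnor fibration
$$f:S^3\smallsetminus T\to S^1,\qquad f(z,w)=\frac{z^p+w^q}{|z^p+w^q|},$$
satisfies $f(\theta\cdot v)=\theta^nf(v)$. The group $C\subseteq S^1$ of $n$-th roots of unity therefore preserves the fiber $F:=f^{-1}(1)\cap X$, and a generator $t\in C$ acts as the monodromy. We put
$$H:=H_1(F)=\Al(T),\qquad \Delta:=\frac{(t^n-1)(t-1)}{(t^p-1)(t^q-1)},\qquad A:=\Lambda/(\Delta),\qquad R:=\Lambda/(t^n-1).$$
Recall that $H$ is a free $A$-module of rank one. The polynomial $\Delta$ is a product of distinct cyclotomic polynomials, with $\Delta(1)=1$ and $\Delta(-1)\neq0$. Hence $A_\Q:=A\otimes\Q$ is a product of fields, each preserved by the involution, and is a direct factor of $R\otimes\Q$. Write $H_\Q:=H\otimes\Q$.

The orbit space of $S^3$ is a 2-sphere. Let $a,b$ be the images of the two exceptional orbits and $o$ the image of $T$. Inside the orbit space of $S^3\times I$ we consider
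$$U:=(S^2\smallsetminus\{a,b\})\times I,\qquad O:=(X/S^1)\times I,\qquad O^\circ:=O\cap U.$$
Thus $O$ is a 3-ball, and $O^\circ$ is the complement in $U$ of a tube around the arc $\{o\}\times I$. Over $U$ the projection from $S^3\times I$ is a principal circle bundle, which is trivial since $U\simeq S^1$.

The map $F\times I\to O$ restricts to a regular $C$-covering of $O^\circ$, with monodromy $\phi:\pi_1(O^\circ)\to C$. Let $\omega\in\pi_1(O^\circ)$ be a meridian of $\{o\}\times I$. As $\partial F$ is connected, $\phi(\omega)$ generates $C$.

\subsection{Surgery in the orbit space}
\begin{definition}
An oriented simple closed curve $c$ in the interior of $O^\circ$ is \textbf{admissible} if it is null-homologous in $O^\circ$ and bounds an embedded disk in the interior of $U$. We give it the framing $+1$ with respect to that disk.
\end{definition}

The disk is allowed to meet $\{o\}\times I$. Since $\phi(c)=1$, the preimage of $c$ in $F\times I$ is a framed link with $n$ components. We choose one of them, $c_0$, and put $c_k:=t^kc_0$ for $k\in\Z/n$. Let $Y_c$ be the result of surgery on $F\times I$ along this link. It inherits an action of $C$. The inclusions of $F\times\{0\}$ and $F\times\{1\}$ induce $\Lambda$-linear maps
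$$i_0,i_1:H\to H_1(Y_c).$$

Let $\beta$ be a small open ball in the interior of $N$ meeting $T$ in an unknotted arc. Then $(S^3\smallsetminus\beta)\times I$ is a 4-ball, and the disk $(T\smallsetminus\beta)\times I$ has boundary $K=T\#-T$. The fiber of $K$ is the boundary connected sum of $F\times\{0\}$ and $F\times\{1\}$. This gives an identification
$$\Al(K)=H\oplus H$$
under which the intersection form is the difference of the forms on the two summands.

\begin{proposition}\label{Prop_Disk}
For every admissible curve $c$, the knot $K$ bounds a smooth fibered disk $D_c\subseteq B^4$ such that $\Al(D_c)=H_1(Y_c)$, and the map $\Al(K)\to\Al(D_c)$ is $(y_0,y_1)\mapsto i_0y_0+i_1y_1$.
\end{proposition}
\begin{proof}
Regard $f$ as a function on $(S^3\smallsetminus T)\times I$. Let $\nu\subseteq O^\circ$ be a thin tubular neighborhood of $c$, and $s$ a section of the circle bundle over $U$. Since $c$ is null-homologous in $O^\circ$, we can write $f\circ s=e^{ih}$ near $\nu$ for a real function $h$. Extend $h$ to $U$ and replace $s$ by $e^{-ih/n}\cdot s$. In the resulting trivialization $U\times S^1$, we have $f(y,\theta)=\theta^n$ for $y$ near $\nu$.

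Remove $\nu\times S^1$ from $S^3\times I$ and glue in $\nu'\times S^1$, where $\nu'$ is the solid torus of the surgery on $c$. Call the result $Z$. The curve $c$ is an unknot with framing $+1$ in a ball in the interior of $U$, and surgery does not change that ball relative to its boundary. Taking the product with $S^1$ gives a diffeomorphism $Z\cong S^3\times I$ relative to the boundary.

The subset $N\times I$ is untouched by the surgery. In particular $\beta\times I\subseteq Z$ is a neighborhood of an arc joining the two boundary components. Homotopic arcs in a 4-manifold are isotopic, so $Z\smallsetminus(\beta\times I)$ is a 4-ball. Its boundary is the same 3-sphere as before the surgery, and by \cite{Cerf} we may identify the ball with $B^4$ relative to this sphere. Let $D_c$ be the disk $(T\smallsetminus\beta)\times I$ in this ball.

The exterior of $D_c$ is the surgered copy $W$ of $X\times I$. The circle action extends over $\nu'\times S^1$, and so does $f$, by the formula $f(y,\theta)=\theta^n$. The extension still satisfies $f(\theta\cdot v)=\theta^nf(v)$, so $f:W\to S^1$ is a fibration with monodromy $t\in C$. Its fiber is obtained from $F\times I$ by replacing $\nu\times C$ with $\nu'\times C$, and is therefore $Y_c$. Nothing has changed near the boundary, which gives the description of the map on Alexander modules.
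\end{proof}

\subsection{Main result}
\begin{theorem}\label{Thm_Main}
Let $T$ be a non-trivial torus knot and $K=T\#-T$. Every metabolizer of $K$ is the kernel of a smooth fibered slice disk in $B^4$.

If $T=T_{2,r^2}$ for an odd prime $r$, infinitely many of these metabolizers $P$ have the following properties:
\begin{itemize}
\item[(a)] $P$ is not the kernel of a homology ribbon disk in any homology 4-ball, and
\item[(b)] there is a character $\chi$ of order $r$ on the double branched cover of $K$ which annihilates $P$ and has $\tau(K,\chi)\neq0$.
\end{itemize}
\end{theorem}

The disks will be the $D_c$. We prove the first assertion in Section \ref{Sec_Realization} and the second in Section \ref{Sec_Obstruction}.

\section{Realizing metabolizers}\label{Sec_Realization}
\subsection{The metabolizers of $T\#-T$}
Write $y\cdot x$ for the intersection form on $H$, and put
$$\langle y,x\rangle:=\sum_{k\in\Z/n}(y\cdot t^kx)\,t^k\in R.$$
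This pairing is linear in $y$ and conjugate linear in $x$, and $\overline{\langle y,x\rangle}=-\langle x,y\rangle$. Its values are killed by $\Delta$, so rationally they lie in the factor $A_\Q$ of $R\otimes\Q$. We use the same notation for their images in $A$ and $A_\Q$.

The constant coefficient of the pairing is the intersection form, which is non-degenerate. Consequently $\langle e,e\rangle$ is a unit of $A_\Q$ when $e$ generates $H$. Since $H$ has rank one over $A$, we also have
\begin{equation}\label{Eq_RankOne}
\langle y,x\rangle\,x=\langle x,x\rangle\,y\qquad\text{for all }x,y\in H_\Q.
\end{equation}

\begin{lemma}\label{Lem_Metabolizers}
The metabolizers of $K$ are the pairwise distinct submodules
$$P_u:=\{(y_0,y_1)\in H\oplus H\mid y_0+uy_1=0\text{ in }H_\Q\},\qquad u\in A_\Q,\quad u\bar u=1.$$
\end{lemma}
\begin{proof}
A submodule of $H_\Q$ has the form $\varepsilon H_\Q$ for an idempotent $\varepsilon=\bar\varepsilon$ of $A_\Q$. If it is isotropic then $(\varepsilon y)\cdot y'=(\varepsilon y)\cdot(\varepsilon y')=0$ for all $y,y'$, so it is zero.

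Hence, for a metabolizer $P$, the subspace $P\otimes\Q$ meets both summands of $H_\Q\oplus H_\Q$ trivially. It is thus the graph of a module automorphism of $H_\Q$, which is multiplication by a unit $-u\in A_\Q$. As $(uy)\cdot(uy')=y\cdot(\bar uuy')$, this graph is isotropic exactly when $u\bar u=1$. Finally, the direct summands of $H\oplus H$ are precisely its intersections with rational subspaces.
\end{proof}

\subsection{The kernel of $D_c$}
Let $c$ be admissible, and let $x\in H$ be the homology class of $c_0$ in $F\times I$. Let $E$ be the exterior of $c_0\cup\dots\cup c_{n-1}$ in $F\times I$, and $\mu$ a meridian of $c_0$. As $H_2(F\times I)=0$, the exact sequence of the pair $(F\times I,E)$ gives
$$H_1(E)=H\oplus R\mu,$$
where $H$ is included by $F\times\{0\}$.

The class of a curve $\alpha\subseteq E$ is found by pushing it down to $F\times\{0\}$. With the appropriate orientation of $\mu$, the coefficient of $t^k\mu$ is the sum of the local intersection numbers of the projections of $\alpha$ and $c_k$ to $F$, taken over the crossings where $\alpha$ is above $c_k$. In particular a class $y\in H_1(F\times\{1\})$ maps to
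\begin{equation}\label{Eq_Top}
y+\langle y,x\rangle\mu\in H_1(E).
\end{equation}

\begin{definition}
The \textbf{self-linking} of $c$ is the element $\ell=\sum_k\ell_kt^k\in R$ such that the framed push-off of $c_0$ has class $x+\ell\mu$ in $H_1(E)$.
\end{definition}

\begin{lemma}\label{Lem_Skew}
We have $\ell-\bar\ell=\langle x,x\rangle$. The integer $\ell(1)$ does not depend on $c$.
\end{lemma}
\begin{proof}
For $k\neq0$, the coefficient $\ell_k$ is the contribution to $x\cdot t^kx$ of the crossings where $c_0$ is above $c_k$. After translating by $t^k$, we see that $\ell_{-k}$ counts the crossings where $c_k$ is above $c_0$, with the two curves in the opposite order. Hence $\ell_k-\ell_{-k}=x\cdot t^kx$. For $k=0$ both sides vanish.

Each crossing of the framed push-off of $c$ above $c$, in a diagram on the disk $X/S^1$, has exactly one lift whose upper strand lies on the push-off of $c_0$. So $\ell(1)$ is, up to a fixed sign, the linking number of $c$ with its push-off in the ball $O$. This linking number may be computed in $S^2\times I$, where it is $1$ by our choice of framing.
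\end{proof}

\begin{proposition}\label{Prop_Kernel}
If $\ell$ is invertible in $A_\Q$, then $P(D_c)=P_u$ with $u=\bar\ell/\ell$.
\end{proposition}
\begin{proof}
We have $H_1(Y_c)=(H\oplus R\mu)/R(x+\ell\mu)$. The images of $i_0$ and $i_1$ in $H_1(Y_c;\Q)$ are killed by $\Delta$, so they lie in the direct summand
$$H_1(Y_c)\otimes_RA_\Q=(H_\Q\oplus A_\Q\mu)/A_\Q(x+\ell\mu).$$
Since $\ell$ is invertible, $i_0$ identifies $H_\Q$ with this summand, and $\mu=-\ell^{-1}x$. By \eqref{Eq_Top}, \eqref{Eq_RankOne} and Lemma \ref{Lem_Skew},
$$i_1y=y-\ell^{-1}\langle y,x\rangle x=\Big(1-\frac{\langle x,x\rangle}{\ell}\Big)y=\frac{\bar\ell}{\ell}\,y.$$
The result follows from Proposition \ref{Prop_Disk}.
\end{proof}

\subsection{Choosing the curve}
We now show that, modulo $\Delta$, the identity of Lemma \ref{Lem_Skew} is the only constraint on the pair $(x,\ell)$.

\begin{lemma}\label{Lem_x}
Every $x\in H$ is the class of a lift $c_0$ of an admissible curve.
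\end{lemma}
\begin{proof}
Let $\gamma\in\ker\phi$, and let $[\gamma]\in H$ be the class of its lift at a fixed base point of $F\times I$. Every element of $H$ has this form, since loops in $F$ can avoid the branch points.

Start with a small unknot in $O^\circ$ and push two fingers across the arc $\{o\}\times I$, along suitable paths and with opposite signs. We obtain a curve $c$ representing $\omega\cdot\gamma\omega^{-1}\gamma^{-1}$. It is null-homologous in $O^\circ$, and it bounds a disk in $U$ because the finger moves are isotopies in $U$. So $c$ is admissible.

Conjugation by $\omega$ acts on the homology of the cover as a generator $t^j$ of $C$. Hence one lift of $c$ has class $(t^j-1)[\gamma]$. Since $j$ is prime to $n$, the elements $t^j-1$ and $t-1$ generate the same ideal of $R$. As $\Delta(1)=1$, they are units in $A$. Thus every class occurs.
\end{proof}

\begin{lemma}\label{Lem_Clasp}
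Let $c$ be admissible, with invariants $(x,\ell)$. For every $k$ and either sign, there is an admissible curve with invariants $\big(x,\ \ell\pm(t^k+t^{-k}-2)\big)$.
\end{lemma}
\begin{proof}
Choose $j\geq1$ with $\phi(\omega)^j=t^k$. Let $G\subseteq U$ be a disk bounded by $c$. Near the top of $U$, and away from $G$, take a ball which contains a meridian of the tube around $\{o\}\times I$. Let $\delta\subseteq O^\circ$ be the $(j,1)$-cable of this meridian. It is unknotted in the ball, and $\phi(\delta)=t^k$.

Let $\delta'$ be an untwisted Whitehead double of $\delta$, with a clasp of either sign, inside a thin solid torus $J\subseteq O^\circ$ around $\delta$. Then $\delta'$ is also unknotted in the ball, so it bounds a disk $G'\subseteq U$ disjoint from $G$. Join $c$ to $\delta'$ by a band in $O^\circ$ whose interior misses $G\cup G'$, and which meets $J$ only in a short final segment. The band sum $c'$ bounds an embedded disk in $U$. Since $\delta'$ is null-homotopic in $J$, the curve $c'$ is homotopic to $c$ in $O^\circ$. So $c'$ is admissible, and its corresponding lift has class $x$.

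Changing one crossing of the clasp makes $\delta'$ trivial in $J$, and turns $c'$ into a curve isotopic to $c$ in $O^\circ$. The two loops at this crossing have monodromy $t^{\pm k}$. Upstairs, this changes one $C$-orbit of crossings. A crossing which contributes $\epsilon t^{\pm k}$ to the self-linking contributes $-\epsilon t^{\mp k}$ once it is changed. Hence, apart from the constant coefficient, the self-linkings of $c$ and $c'$ differ by $\pm(t^k+t^{-k})$, and the two clasps give the two signs. The constant coefficient is then determined by the second part of Lemma \ref{Lem_Skew}.
\end{proof}

\begin{proposition}\label{Prop_AllPairs}
Let $x\in H$ and $\ell\in A$ satisfy $\ell-\bar\ell=\langle x,x\rangle$ in $A$. There is an admissible curve with $[c_0]=x$ whose self-linking maps to $\ell$.
\end{proposition}
\begin{proof}
Lemma \ref{Lem_x} gives an admissible curve with the right $x$. By Lemma \ref{Lem_Skew}, the image of its self-linking differs from $\ell$ by an element $v\in A$ with $\bar v=v$.

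Let $A^+\subseteq A$ be the image of $\Z[t+t^{-1}]$. The relation $t^2=(t+t^{-1})t-1$ shows that $A=A^++tA^+$. Write $v=v_0+tv_1$ with $v_0,v_1\in A^+$. Then $(t-t^{-1})v_1=0$, and $v_1=0$ because $\Delta(\pm1)\neq0$. So $v\in A^+$.

The polynomial $\Delta$, normalized to be symmetric, has value $1$ at $t=1$. Subtracting a multiple of it, we can lift $v$ to a symmetric Laurent polynomial which vanishes at $t=1$. Such a polynomial is an integer combination of the $t^k+t^{-k}-2$, so we conclude by repeated use of Lemma \ref{Lem_Clasp}.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{Thm_Main}]
By Lemma \ref{Lem_Metabolizers}, we must realize $P_u$ for a given $u\in A_\Q$ with $u\bar u=1$. Let $e$ generate $H$, and let $\varepsilon\in A_\Q$ be the idempotent of the field factors in which $u\neq1$. Put $x'=\varepsilon e$, and define $\ell'\in A_\Q$ factor by factor:
$$\ell'=\frac{\langle e,e\rangle}{1-u}\quad\text{where }u\neq1,\qquad\qquad \ell'=1\quad\text{where }u=1.$$
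Then $\ell'$ is a unit. From $\overline{\langle e,e\rangle}=-\langle e,e\rangle$ and $\bar u=u^{-1}$ we get
$$\overline{\ell'}=u\ell',\qquad \ell'-\overline{\ell'}=\langle x',x'\rangle.$$
For a suitable positive integer $k$, we have $x:=kx'\in H$ and $\ell:=k^2\ell'\in A$, and these satisfy the same two equations. Proposition \ref{Prop_AllPairs} provides an admissible curve $c$ with these invariants, and $P(D_c)=P_u$ by Proposition \ref{Prop_Kernel}.
\end{proof}

\section{Metabolizers which are not ribbon}\label{Sec_Obstruction}
From now on $r$ is an odd prime, $T=T_{2,r^2}$ and $K=T\#-T$. We first constrain the kernels of homology ribbon disks, and then write down metabolizers which violate the constraint. The following lemma is a version of the argument of \cite{CG78}.

\begin{lemma}\label{Lem_RibbonBound}
Let $D$ be a homology ribbon disk for a knot $K'$, in any homology 4-ball. If a non-zero character $\chi:H_1(\Sigma(K'))\to\Z/r$ annihilates $P(D)$, then
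$$|\sigma(\Sigma(K'),\chi)|\leq\eta(\Sigma(K'),\chi)+1.$$
\end{lemma}
\begin{proof}
Put $M=\Sigma(K')$ and $V=\Sigma(D)$. The map $\Al(K')\to\Al(D)$ is onto and its kernel lies in $P(D)$. By \eqref{Eq_Branched}, the character $\chi$ extends over $V$, and $H_1(M)\to H_1(V)$ is onto. In particular $H_1(V,M;\F_r)=0$.

Let $\zeta=e^{2\pi i/r}$. The twisted homology of $(V,M)$ is computed by a finite free complex over $\Z[\zeta]$, whose reduction modulo $1-\zeta$ computes $H_*(V,M;\F_r)$. Reduction can only lower the rank of a matrix, so $H_1(V,M;\C_\chi)=0$, and likewise for the conjugate character. It follows that $\dim H_1(V;\C_\chi)\leq\eta(M,\chi)$, and by duality $H_3(V;\C_\chi)=0$. The groups in degrees $0$ and $4$ vanish too.

Since $V$ is a rational homology ball, it has Euler characteristic $1$ and signature $0$. Therefore
$$|\sigma(M,\chi)|\leq\dim H_2(V;\C_\chi)=1+\dim H_1(V;\C_\chi)\leq1+\eta(M,\chi).\qedhere$$
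\end{proof}

Let $K_m$ be the sum of $m$ copies of $K$. The manifold $L:=\Sigma(T)$ is, up to orientation, $r^2$-surgery on the unknot. So $\Sigma(K_m)$ is the sum of $m$ copies of $L$ and $m$ copies of $-L$. Let $\mathcal X_m$ be the group of characters $H_1(\Sigma(K_m))\to\Z/r$ which vanish on all copies of $-L$. It is an $\F_r$-vector space of dimension $m$.

\begin{proposition}\label{Prop_Obstruction}
If $D$ is a homology ribbon disk for $K_m$, no non-zero element of $\mathcal X_m$ annihilates $P(D)$.
\end{proposition}
\begin{proof}
Suppose that $\chi\in\mathcal X_m$ is non-zero on exactly $k\geq1$ summands. By Proposition \ref{Prop_Lens}, these summands contribute to the signature defect with the same sign, and each contribution has absolute value $2j(r-j)-1\geq3$ for some $0<j<r$. Thus
\begin{equation}\label{Eq_Sigma}
|\sigma(\Sigma(K_m),\chi)|\geq3k.
\end{equation}
A lens space has no first homology with coefficients in $\C_\chi$, and has zeroth homology only when $\chi$ is trivial on it. The Mayer--Vietoris sequence then gives $\eta(\Sigma(K_m),\chi)=k-1$. As $3k>k$, Lemma \ref{Lem_RibbonBound} shows that $\chi$ does not annihilate $P(D)$.
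\end{proof}

For an integer $j$ prime to $r$, put
$$\lambda_j:=r+j(t-t^{-1})\in A,\qquad Q_j:=\{(y_0,y_1)\in H\oplus H\mid \lambda_jy_0+\bar\lambda_jy_1=0\}.$$

\begin{proposition}\label{Prop_Examples}
The $Q_j$ are pairwise distinct metabolizers of $K$. Every character $H_1(\Sigma(K))\to\Z/r$ annihilates $Q_j$.
\end{proposition}
\begin{proof}
At a root of $\Delta$, the value of $\lambda_j$ has real part $r$, so $\lambda_j$ is a unit of $A_\Q$. Hence $Q_j=P_u$ with $u=\bar\lambda_j/\lambda_j$. These elements $u$ are distinct, because $t-t^{-1}$ is a unit of $A_\Q$. Lemma \ref{Lem_Metabolizers} gives the first claim.

Put $s=t+1$ and $q=r^2$, and let $\m=(r,s)\subseteq\Lambda$. We have
$$\Delta=\frac{(s-1)^q+1}{s}=q-\binom q2s+\binom q3s^2-\cdots.$$
Both $q$ and $\binom q2$ are divisible by $r^2$, so $\Delta\in\m^2$. Therefore $\m A/\m^2A=\m/\m^2$, which is the $\F_r$-vector space with basis $r,s$.

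Now $t-t^{-1}=t^{-1}(t-1)s\equiv2s$ modulo $\m^2$. So $\lambda_j$ and $\bar\lambda_j$ lie in $\m A$, with classes $r+2js$ and $r-2js$. These classes are linearly independent, since $r$ is odd and does not divide $j$. Identifying $H$ with $A$, we see that $\lambda_jy_0+\bar\lambda_jy_1=0$ forces $y_0,y_1\in\m A$. Thus $Q_j\subseteq\m\Al(K)$. By \eqref{Eq_Branched}, every character with values in $\Z/r$ annihilates $\m\Al(K)$.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{Thm_Main}]
Take $P=Q_j$, and let $\chi$ be a non-zero element of $\mathcal X_1$. It annihilates $P$ by Proposition \ref{Prop_Examples}, so Proposition \ref{Prop_Obstruction} gives (a).

The cover of $L\#-L$ associated to $\chi$ is a sum of lens spaces, namely the $r$-fold cover of $L$ and $r$ copies of $-L$. It is therefore a rational homology sphere. Property (b) now follows from \eqref{Eq_Sigma} and Proposition \ref{Prop_Tau}.
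\end{proof}

\begin{example}
For $T=T_{2,9}$ we have $A=\Z[t]/(t^8-t^7+\dots-t+1)$. The submodule of $A\oplus A$ defined by
$$(3+t-t^{-1})\,y_0+(3-t+t^{-1})\,y_1=0$$
is the kernel of a smooth fibered slice disk for $T\#-T$, and of no ribbon disk.
\end{example}

\begin{remark}
The examples show exactly where the argument behind Question 2 breaks. Let $D$ be a disk with $P(D)=Q_j$. The character $\chi$ above vanishes on the image of $P(D)$ in $H_1(\Sigma(K))$. By the theorem of Casson and Gordon it does not extend over $\Sigma(D)$, even with values in a larger cyclic $r$-group. So the kernel of $H_1(\Sigma(K))\to H_1(\Sigma(D))$ is not contained in the image of $P(D)$.
\end{remark}

\section{Distance to ribbon disks}\label{Sec_Distance}
A \textbf{stabilization} of a surface in $B^4$ is the result of an orientation-preserving surgery along an embedded 1-handle $B^1\times B^2$.

\begin{definition}\label{Def_Distance}
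Let $D,D'\subseteq B^4$ be locally flat disks with the same boundary. Their \textbf{stabilization distance} $d(D,D')$ is the least $g$ such that they become isotopic relative to the boundary after each has undergone $g$ stabilizations and any number of local connected sums with knotted 2-spheres.
\end{definition}

We use two standard consequences of van Kampen's theorem, which also underlie the bounds of \cite{MP}. Connected sum with a knotted sphere adds a direct summand to the Alexander module. A stabilization identifies two meridians in the fundamental group, and so takes the quotient of the Alexander module by a cyclic submodule.

\begin{theorem}\label{Thm_Distance}
For each $m\geq1$, the sum of $m$ copies of $T_{2,9}\#-T_{2,9}$ bounds a smooth disk $D_m\subseteq B^4$ such that $d(D_m,D')\geq m/2$ for every homology ribbon disk $D'\subseteq B^4$ with the same boundary.
\end{theorem}
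\begin{proof}
Take $r=3$, and let $D_m$ be the boundary connected sum of $m$ copies of a smooth disk with kernel $Q_1$. Then $P:=P(D_m)$ is the direct sum of $m$ copies of $Q_1$. By Proposition \ref{Prop_Examples}, every element of $\mathcal X_m$ annihilates $P$.

Let $D'$ be a homology ribbon disk with $d(D_m,D')=g$, and let $S$ be a surface obtained from both disks as in Definition \ref{Def_Distance}. Then $P(D')\subseteq P(S)$. Let $B$ be the image of $P(D')$ in $\Al(K_m)/P$. It is a finitely generated $A$-module with no $\Z$-torsion.

The module $\Al(S)\otimes\Q$ is the quotient of a module containing $\Al(D_m)\otimes\Q$ by a submodule with $g$ generators, and $B\otimes\Q$ embeds in this submodule. Since $\Q[t^{\pm1}]$ is a principal ideal domain, $B\otimes\Q$ is also generated by $g$ elements.

Here $\Delta=\Phi_6\Phi_{18}$ is a product of two cyclotomic polynomials. Consider the exact sequence
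$$0\longrightarrow\ker(\Phi_6:B\to B)\longrightarrow B\longrightarrow\Phi_6B\longrightarrow0.$$
The outer terms are torsion-free modules of rank at most $g$ over the Dedekind domains $\Lambda/(\Phi_6)$ and $\Lambda/(\Phi_{18})$, so they are projective. With $\m=(3,t+1)$, it follows that $\dim_{\F_3}B/\m B\leq2g$.

Each character in $\mathcal X_m$ annihilates $P$ and $\m\Al(K_m)$, and hence defines a linear form on $B/\m B$. If this form is zero then the character annihilates $P(D')$, so it is zero by Proposition \ref{Prop_Obstruction}. Thus $\mathcal X_m$ embeds in the dual of $B/\m B$, and $m\leq2g$.
\end{proof}

\small
\begin{thebibliography}{KLW01}

\bibitem[Cer68]{Cerf}
J.~Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[CG78]{CG78}
A.~J. Casson and C.~McA. Gordon, On slice knots in dimension three, \emph{Proc. Sympos. Pure Math.} 32, Part 2 (1978), 39--53.

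\bibitem[CG86]{CG86}
A.~J. Casson and C.~McA. Gordon, Cobordism of classical knots, in \emph{\`A la recherche de la topologie perdue}, Progr. Math. 62, Birkh\"auser, 1986, 181--199.

\bibitem[Fox62]{Fox}
R.~H. Fox, Some problems in knot theory, in \emph{Topology of 3-manifolds and related topics}, Prentice-Hall, 1962, 168--176.

\bibitem[Fri04]{Friedl}
S.~Friedl, Eta invariants as sliceness obstructions and their relation to Casson--Gordon invariants, \emph{Algebr. Geom. Topol.} 4 (2004), 893--934.

\bibitem[Gil83]{Gilmer83}
P.~M. Gilmer, Slice knots in $S^3$, \emph{Quart. J. Math. Oxford} 34 (1983), 305--322.

\bibitem[Gil93]{Gilmer93}
P.~M. Gilmer, Classical knot and link concordance, \emph{Comment. Math. Helv.} 68 (1993), 1--19.

\bibitem[GL13]{GL}
P.~M. Gilmer and C.~Livingston, On surgery curves for genus-one slice knots, \emph{Pacific J. Math.} 265 (2013), 405--425.

\bibitem[Hil12]{Hillman}
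J.~Hillman, \emph{Algebraic invariants of links}, 2nd ed., World Scientific, 2012.

\bibitem[KLW01]{KLW}
P.~Kirk, C.~Livingston and Z.~Wang, The Gassner representation for string links, \emph{Commun. Contemp. Math.} 3 (2001), 87--136.

\bibitem[Let00]{Letsche}
C.~F. Letsche, An obstruction to slicing knots using the eta invariant, \emph{Math. Proc. Cambridge Philos. Soc.} 128 (2000), 301--319.

\bibitem[Lev65]{Levine}
J.~Levine, A characterization of knot polynomials, \emph{Topology} 4 (1965), 135--141.

\bibitem[MP19]{MP}
A.~N. Miller and M.~Powell, Stabilization distance between surfaces, \emph{Enseign. Math.} 65 (2019), 397--440.

\bibitem[MZ22]{MZ}
J.~Meier and A.~Zupan, Generalized square knots and homotopy 4-spheres, \emph{J. Differential Geom.} 122 (2022), 69--129.

\bibitem[Pao78]{Pao}
P.~S. Pao, Nonlinear circle actions on the 4-sphere and twisting spun knots, \emph{Topology} 17 (1978), 291--296.

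\bibitem[Zee65]{Zeeman}
E.~C. Zeeman, Twisting spun knots, \emph{Trans. Amer. Math. Soc.} 115 (1965), 471--495.

\end{thebibliography}
\end{document}
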